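# Equilibrium Payoffs of a Patient Player with Persistent Private Information

Claude

*Autonomous unpublished manuscript*

A patient player privately knows his payoff function and faces a sequence of short-run opponents in an arbitrary finite stage game. There are no commitment types. Under an interiority condition, I show that his set of perfect Bayesian equilibrium payoffs converges as the discount factor tends to one, and that the limit is the same for all full-support priors. I characterize this limit. The characterization replaces beliefs by their exponential rates and prices departures from expected play by relative entropy. It implies that a commitment payoff vector is attainable as soon as one type could sustain it under complete information. I also show that the limit is not a semialgebraic function of the stage game. The linear programs that solve the known special cases therefore have no general counterpart.

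## 1. Introduction

How much commitment power can a long-run player obtain from his opponents' uncertainty about his preferences? When his preferences are known, Fudenberg, Kreps and Maskin (1990) and Fudenberg and Levine (1994) give the answer. He must be willing to play every action over which he mixes, so a mixed commitment is worth no more to him than its worst realization. When he may be a commitment type, Fudenberg and Levine (1992) show that he can secure his commitment payoff.

Pei (2020, 2021) studies the case in between. All types are rational, and they differ in a persistent cost of lying or of effort. He shows that this private information raises the highest equilibrium payoff, and he computes that payoff by a linear program. His arguments use the order of the types and the structure of two particular classes of games. To my knowledge, no characterization is available for general stage games, nor is it known that the equilibrium payoff set has a limit.

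Theorem 1 provides both. The relevant state variable is the vector $x$ such that type $\theta$ has probability about $e^{-x_\theta/(1-\delta)}$. Unexpected play lets this vector fall at a rate given by relative entropy. A type with exponentially small probability therefore has two uses. He can surprise the short-run players for a positive fraction of discounted time. He can also take over at unlikely histories where the other types could not be given what they were promised. The limit payoff set is the union of the sets that are self-generating under two conditions expressing these uses.

Theorem 2 is a consequence that requires no order on types. Take any payoff vector that the patient player could obtain by committing. If a single type could sustain it under complete information, then it is a limit equilibrium payoff under every full-support prior.

Theorem 3 shows that the entropy terms cannot be removed. In a family of games with two types, the highest sum of payoffs depends on the ratio of the logarithms of two small mixing probabilities. No finite system of polynomial inequalities describes the limit set.

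The results assume that realized stage-game actions are observed and that short-run players' payoffs do not depend on the type. They also use an interiority condition, which holds in an open set of games but not in all games. Section 2 discusses it.

**Related Literature:** The closest papers are Pei (2020), published in revised form in 2023, and Pei (2021). The idea that one rational type can provide cover for another over unboundedly many periods is Pei's.

For two patient players, Hart (1985) and Shalev (1994) characterize equilibrium payoffs without discounting, and Pęski (2008, 2014) does so with discounting. Cripps and Thomas (2003) show that Shalev's conditions are necessary when only the informed player is patient. As Pei (2021) notes, they are not sufficient when the opponents are myopic. My interiority condition is the analogue of Pęski's (2014) assumption that there is an open set of the belief-free payoffs of Hörner and Lovo (2009). Hörner, Takahashi and Vieille (2015) study types that follow an irreducible Markov chain, which excludes permanent types.

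I borrow self-generation from Abreu, Pearce and Stacchetti (1990), and promises to zero-probability types from Hart (1985). Shrinking a payoff set toward an interior point and working with tangent balls follows Fudenberg, Levine and Maskin (1994) and Pęski (2014). The control of errors by quadratic penalties is in the spirit of Blackwell (1956). Gossner (2011) uses relative entropy to bound prediction errors that vanish in the patient limit. Here relative entropy enters the limit itself.

## 2. Model

Player 1 has a type $\theta\in\Theta=\{1,\dots,n\}$, which is drawn once from a full-support prior $\pi$ and is known only to him. Each period begins with a public signal that is uniform on $[0,1]$. Player 1 then chooses $a\in A$, and a new short-run player simultaneously chooses $b\in B$. Both sets are finite, $|A|\ge2$, and realized actions are public.

The short-run player receives $u_0(a,b)$. Type $\theta$ receives $u_\theta(a,b)$ and maximizes his average payoff with discount factor $\delta$. I write $u=(u_1,\dots,u_n)$ and $\varepsilon=1-\delta$.

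An *equilibrium* is a perfect Bayesian equilibrium in the sense of Fudenberg and Tirole (1991). Every short-run player and every type best replies at every history. Beliefs respond only to player 1's actions. They follow Bayes' rule after any action that has positive probability under the current belief, and are unrestricted after other actions. Let $E_\delta(\pi)\subset\mathbb R^n$ be the set of equilibrium payoff vectors of the $n$ types.

Let $\mathcal P$ be the set of pairs $(\alpha,\beta)\in\Delta(A)\times\Delta(B)$ such that $\beta$ best replies to $\alpha$. The set of *commitment payoffs* and its support function are
$$F=\operatorname{conv}\{u(\alpha,\beta):(\alpha,\beta)\in\mathcal P\},\qquad \bar k(\lambda)=\max_{f\in F}\lambda\cdot f .$$
Let $\Lambda_\theta$ be the set of unit vectors $\lambda$ with $\lambda_j\le0$ for all $j\ne\theta$. Define
$$k(\lambda)=\sup_{(\alpha,\beta)\in\mathcal P}\ \min_{a\in A(\lambda,\alpha)}\lambda\cdot u(a,\beta),\qquad W_\theta=\{w:\lambda\cdot w\le k(\lambda)\text{ for all }\lambda\in\Lambda_\theta\},$$
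where $A(\lambda,\alpha)=A$ if $\lambda\le0$, and $A(\lambda,\alpha)=\operatorname{supp}\alpha$ otherwise. These are the Fudenberg–Levine inequalities for the game in which the type is known to be $\theta$. Each coordinate $j\neq\theta$ is an upper bound on what type $j$ could earn in that game.

**Assumption 1.** *The set $\bigcap_\theta W_\theta$ has nonempty interior.*

With one type, this says that the Fudenberg–Kreps–Maskin interval is nondegenerate. In general it holds if some $c\in\mathbb R^n$ has the following two properties, both of which survive small changes in $c$.

- For each $\theta$, some lottery over pairs in $\mathcal P$ with pure $\alpha$ gives type $\theta$ more than $c_\theta$ and gives every $j\ne\theta$ less than $c_j$.
- For some $(\alpha,\beta)\in\mathcal P$, $\max_a u_\theta(a,\beta)<c_\theta$ for all $\theta$.

**Remark:** Consider the normal form of Pei's (2020) communication game, with any distinct lying costs. Describe an outcome by the probabilities of the high action and of a lie. The honest rule and the two constant rules yield three non-collinear outcomes. Take a small disc in their triangle near the honest outcome, and let $c_\theta$ be slightly below type $\theta$'s best payoff on the disc. Both properties then hold.

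Pei's receivers observe only the realized state and message, not the whole reporting rule, so his model is not literally a special case of mine. Assumption 1 fails in the product choice game with two actions and two additive effort costs, where $W_1\cap W_2$ lies in a line.

## 3. Results

### 3.1 The Limit Payoff Set

A *state* is an element of
$$X=\{x\in[0,\infty]^n:\min_\theta x_\theta=0\}.$$
It stands for a belief of order $e^{-x_\theta/\varepsilon}$ on type $\theta$. Every fixed full-support prior corresponds to $x=0$. The state $e^\theta$, equal to $0$ at $\theta$ and $\infty$ elsewhere, means that the type is known to be $\theta$. Let
$$C(x)=\{z\in\mathbb R^n_+: z_\theta=0\text{ whenever }x_\theta<\infty\}.$$

Suppose that $w$ is promised to player 1, and that he plays with frequency $\mu\in\Delta(A)$ against $\beta$ for a stretch of discounted length $t$. The remaining promise is
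$$w[t,\mu,\beta]=\frac{w-t\,u(\mu,\beta)}{1-t}.$$
Updating promises this way makes every type indifferent among all actions. If the short-run players expect $\alpha$, the surprise in $\mu$ is the relative entropy $D(\mu\|\alpha)=\sum_a\mu(a)\log\frac{\mu(a)}{\alpha(a)}$.

A *family* $R$ assigns to each state a convex set $R(x)\subset\mathbb R^n$, possibly empty, with $R(x)+C(x)=R(x)$. A point has *depth* $\zeta$ in a set if the closed ball of radius $\zeta$ around it lies in the set. Let $R^\zeta(x)$ be the set of points of depth $\zeta$ in $R(x)$, and let $Z^\zeta=\bigcup_xR^\zeta(x)$.

**Definition 1.** Fix $R$, $\zeta>0$, $x\in X$ and $w\in R(x)$.

The point $w$ is *covered* if there are $t\in[\zeta,\frac12]$ and $(\alpha,\beta)\in\mathcal P$ with the following two properties.

- (C1) For every $\mu$ with $D(\mu\|\alpha)<\infty$, there is a state $\tilde x\ge x-tD(\mu\|\alpha)\mathbf 1$ such that $w[t,\mu,\beta]\in R^\zeta(\tilde x)$.
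- (C2) Either $w[t,\mu,\beta]\in Z^\zeta$ for all $\mu\in\Delta(A)$, or $w[t',\mu,\beta]\in Z^\zeta+\mathbb R^n_+$ for all $t'\le t$ and all $\mu$ with $D(\mu\|\alpha)<\infty$.

The point $w$ is *delivered to $\theta$* if there are $t\in[0,\frac12]$, $(\alpha,\beta)\in\mathcal P$, a frequency $\mu$ with $D(\mu\|\alpha)<\infty$, and a state $x^*$ with $x^*_\theta<\infty$, such that:

- (D1) $w[t,\mu,\beta]\in R^\zeta(x^*)\cap R^{\zeta t}(x)$;
- (D2) $x_\theta-x^*_\theta\ge-\log(1-t)\,D(\mu\|\alpha)$;
- (D3) $x^*_j-x^*_\theta\ge x_j-x_\theta+\zeta$ for all $j\ne\theta$.

The point is *generated* if it is covered and is delivered to every $\theta$ with $x_\theta<\infty$. The family is *self-generating* if, for some $\zeta>0$ and some bounded set, every point of every $R(x)$ is a convex combination of generated points of $R(x)$ in that bounded set, plus an element of $C(x)$.

Condition (C1) says that, whatever player 1 does, there are enough types available to carry the continuation. Condition (C2) deters actions outside the support of $\alpha$. Delivery says that type $\theta$ has one path on which his promise is kept. He pays for any surprise on that path with his rarity (D2), and he becomes more likely relative to every other type (D3).

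Define
$$W=\operatorname{cl}\bigcup\{R(0):R\text{ is self-generating}\}.$$
This set depends only on the stage game.

**Theorem 1.** *Under Assumption 1, $W$ is nonempty, compact and convex. For every full-support prior $\pi$,*
$$E_\delta(\pi)\to W\quad\text{in Hausdorff distance as }\delta\to1 .$$
*The same holds for full-support priors $\pi_\delta$ such that $(1-\delta)\log\min_\theta\pi_\delta(\theta)\to0$.*

The proof is in Section 4.

### 3.2 Commitment Payoffs

Let $Z^*$ be the closure of the union of $R(x)$ over all states and all self-generating families.

**Theorem 2.** *Under Assumption 1, $F\cap Z^*\subset W$. In particular,*
$$\operatorname{conv}\Big(F\cap\bigcup_\theta W_\theta\Big)\subset W .$$

The proof is in Section 4.4. For an illustration, take the normal form of Pei's game with lying costs below one. Let $v^*\in F$ be the vector of highest payoffs in his Theorem 1, and let type 1 have the highest cost. Honest communication gives type 1 exactly $v^*_1$ and gives the others less than $v^*$. Distrust holds every type to zero. Hence $v^*\in W_1$, and Theorem 2 shows that $v^*$ is attainable.

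## 4. Proof of Theorem 1

### 4.1 Preliminaries

The notion of self-generation is unchanged by translating $u$ or multiplying it by a positive number. I normalize so that $|u_\theta|\le1/\sqrt n$ and $\bigcap_\theta W_\theta$ contains $B_{3r}$ for some $r>0$. Here $B(z,r)$ is the closed Euclidean ball and $B_r=B(0,r)$. All payoff vectors then have norm at most one, and $r\le1/3$.

Two observations will be used repeatedly. First, the conditions of Definition 1 are preserved when $R$ grows or $\zeta$ falls. The statewise convex hull of two self-generating families is therefore self-generating. Second, for $w$ in a bounded set, taking $t=\zeta$ and any pair in $\mathcal P$ shows that
$$w\in R^\gamma(\tilde x)\text{ and }\tilde x\ge x\ \Longrightarrow\ w\text{ is covered at }x\text{ whenever }\zeta/\gamma\text{ is small enough.}\tag{4.1}$$

For a unit vector $\lambda$, the *top* of $B(z,r')$ is $z+r'\lambda$, and its *height* is $\lambda\cdot z+r'$. Suppose that $\mathcal S$ is a compact union of balls and that $w\notin B_r$ is an extreme point of $\operatorname{conv}(\mathcal S\cup B_r)$. A supporting hyperplane at $w$ gives a direction $\lambda$ in which $w$ is the top of a highest ball of $\mathcal S$, and $\lambda\cdot w\ge r$.

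Given $\rho\in[\frac12,1)$, put $\eta=(1-\rho)r/2$.

**Lemma 1.**

*(i) Let $w$ be the top of a ball of radius at least $\eta/2$. Let $|w'-w|\le e$, and let $B'$ be a ball whose center is within $e$ of the first center. Then $w'$ has depth $\operatorname{height}(B')-\lambda\cdot w'-4e^2/\eta$ in $B'$, provided that this number is positive.*

*(ii) If $|h|\le1$, $0\le\omega\le\rho$ and $\omega h+\eta\ge r-\eta$, then $h\ge r$, $\omega\ge r/2$ and $\omega h+\eta\le h-\eta$.*

*Proof.* For (i), use $|r'\lambda+z|\le r'+\lambda\cdot z+|z|^2/(2r')$ with $|z|\le 2e$. For (ii), the hypothesis says that $\omega h\ge\rho r$. This gives the first two claims, and then $\omega h\le h-(1-\rho)r=h-2\eta$. ∎

**Lemma 2.**

*(i) Suppose that $\lambda\cdot z+r'<k(\lambda)$ for all $\lambda\in\Lambda_\theta$, where $r'>0$. The family equal to $B(z,r')+C(e^\theta)$ at $e^\theta$, and empty elsewhere, is self-generating.*

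*(ii) The family $R^0$ given by $B_{2r}+C(e^\theta)$ at each $e^\theta$, and by $B_r+C(x)$ at all other states, is self-generating.*

*Proof.* (i) The extreme points are $w=z+r'\lambda$ with $\lambda\in\Lambda_\theta$. Choose $(\alpha,\beta)\in\mathcal P$ with $\lambda\cdot u(a,\beta)>\lambda\cdot w$ for all $a\in A(\lambda,\alpha)$. For small $t$, the point $w[t,\mu,\beta]$ is interior to the ball for every $\mu$ supported on $A(\lambda,\alpha)$. This gives (C1) with $\tilde x=e^\theta$, and delivery with $\mu=\alpha$ and $x^*=e^\theta$.

If $\lambda\le0$, it also gives the first alternative in (C2). If $\lambda_\theta>0$, then $w$ is interior to $B(z,r')+\mathbb R^n_+$, which gives the second alternative. The same choices work for nearby $\lambda$, so compactness yields a common $\zeta$.

(ii) Part (i) handles the states $e^\theta$. At any other state, a point of $B_r$ has depth $r$ at each $e^\theta$. It is covered by (4.1), and is delivered with $t=0$ and $x^*=e^\theta$. ∎

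I also use the Gibbs inequality $\sum_a\mu(a)\ell(a)\le D(\mu\|\alpha)+\log\sum_a\alpha(a)e^{\ell(a)}$ and Pinsker's inequality $\|\mu-\alpha\|_1\le\sqrt{2D(\mu\|\alpha)}$.

### 4.2 Payoff Upper Bound

**Proposition 1.** *For every $\gamma>0$, there are $s>0$ and $\underline\delta<1$ with the following property. If $\delta>\underline\delta$ and $\varepsilon\log(1/\pi_\theta)\le s$ for all $\theta$, then every point of $E_\delta(\pi)$ is within $\gamma$ of $W$.*

The proof builds a self-generating family out of the equilibria at a single large $\delta$.

Fix $\rho$ with $3(1-\rho)\le\gamma$. Choose positive constants $\iota,\tau,\sigma,s$ in this order, each small enough given those before it, and put $\bar T=2\sigma/\iota$. Then let $\varepsilon$ be small, and set $\zeta=\varepsilon^3$. The symbol $O(\cdot)$ hides absolute constants. The symbol $o(\cdot)$ refers to $\varepsilon\to0$ and is uniform over all beliefs and equilibria. "Of order $\varepsilon$" means at least a uniform positive constant times $\varepsilon$.

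**Step 1: One period of equilibrium play.** For a belief $p$, let $N(p)$ be the set of payoff vectors of continuation equilibria that start from $p$ just after the public signal. Types outside the support of $p$ are assigned their best-reply payoffs. Let $V(p)=\operatorname{conv}N(p)$.

For $v\in N(p)$, fix such an equilibrium. Let $\alpha_\theta$ and $\beta$ be the current mixed actions, let $\alpha=\sum_\theta p_\theta\alpha_\theta$, and let $p^a$ be the belief after $a$. Put
$$v^a=v[\varepsilon,a,\beta]=v+\varepsilon\,(v-u(a,\beta))+o(\varepsilon).$$
The continuation payoff after $a$, averaged over $b$ and the next signal, lies in $V(p^a)$. It is at most $v^a$, with equality for each type who plays $a$. Hence
$$v^a\in V(p^a)+\mathbb R^n_+,\quad\text{with zero excess on }\operatorname{supp}p^a\text{ if }\alpha(a)>0.\tag{4.2}$$

The mixed actions to which $\beta$ best replies form one of finitely many polytopes. There is therefore a constant $K$, depending only on the stage game, for which this polytope contains points $\hat\alpha$ and $\bar\alpha$ with
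$$\hat\alpha\le(1+K\varepsilon)\alpha,\qquad \hat\alpha\ge\varepsilon/K\text{ on }\operatorname{supp}\hat\alpha,\qquad \bar\alpha\ge1/K\text{ on }\operatorname{supp}\alpha.\tag{4.3}$$
To obtain $\hat\alpha$, write $\alpha$ as a mixture of vertices, delete the weights below $\varepsilon$, and renormalize. For $\bar\alpha$, take the average of all the vertices.

**Step 2: The family.** Let $y_j(p)=-\rho\varepsilon\log p_j$, so that $0\le\min_jy_j\le\varepsilon\log n$. A vector $d\in\mathbb R^n_+$ will record the discrepancy between the state and $y(p)$. For each $p$ and $v\in V(p)$, I introduce two kinds of balls.

*Balls of the first kind* treat all nearly most likely types as tied. For $|d|\le s/2$, and $f=u(\alpha_f,\beta_f)$ with $(\alpha_f,\beta_f)\in\mathcal P$, place at the state $x^{\mathrm I}(p,d)=(y(p)+d-s\mathbf 1)^+$ the ball
$$B^{\mathrm I}(v,d,f)=B\Big(\tau f+(1-\tau)\rho v,\ \ (1-\tau)\big(1-\tfrac{\tau}{16}\big)\eta-\tfrac{48\tau|d|^2}{s^2}\Big).$$

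*Balls of the second kind* follow likelihood ratios. For $d$ such that $\omega(d)=\rho-|d|^2/\sigma^2\ge0$, let
$$m=\min_j(y_j+d_j),\qquad x^{\mathrm{II}}(p,d)=y(p)+d-m\mathbf 1,\qquad q(p,d)=2\sigma-m\in[\sigma/2,2\sigma].$$
A *debt* consists of a time $T\ge0$, a pair $(\alpha',\beta')\in\mathcal P$ and a frequency $\mu'$ with $D(\mu'\|\alpha')<\infty$, such that
$$T\,\big(D(\mu'\|\alpha')+\iota\big)\le q(p,d).$$
It represents surprises that are owed to player 1 but have not yet been played. Note that $T\le\bar T$. For each debt, place at $x^{\mathrm{II}}(p,d)$ the ball
$$B^{\mathrm{II}}(v,d;T)=B\Big((1-e^{-T})u(\mu',\beta')+e^{-T}\omega(d)v,\ \ e^{-T}\big(1-\tfrac T8\big)\eta\Big).$$
For fixed $(p,v,d)$ the union of these balls is compact, because $D$ is lower semicontinuous. All balls of both kinds have radius at least $\eta/2$.

Let $R(x)$ be the convex hull of $R^0(x)$ and all the balls placed at $x$, plus $C(x)$. Under the hypothesis of the proposition, $x^{\mathrm I}(\pi,0)=0$. Every $v\in E_\delta(\pi)$ is then within $1-\rho+2\tau\le\gamma$ of $R(0)$. It remains to show that $R$ is self-generating.

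The centers are affine in $v$, so it suffices to treat balls with $v\in N(p)$. The points of $R^0$ are handled by Lemma 2.

Next, for $|d|\le s/2$,
$$x^{\mathrm I}(p,d)=x^{\mathrm{II}}(p,d'),\qquad\text{where } d'_j=\max\{d_j,\,s-y_j\}\in[0,s].\tag{4.4}$$
Choose $s$ so that $4ns^2/\sigma^2\le\tau\eta/32$. If $|d|\ge s/4$, then
$$B^{\mathrm I}(v,d,f)\subset B(\rho v,\eta-\tau)\subset B^{\mathrm{II}}(v,d';0).$$
So balls of the first kind need to be treated only when $|d|<s/4$.

In the next two steps, $\lambda$ is the supporting direction at the extreme point under consideration. I write $h=\lambda\cdot v$ and $g(\cdot)=\lambda\cdot u(\cdot,\beta)$, where $\beta$ is as in Step 1. The vector $\mathbf 1_{-\theta}$ is $0$ at $\theta$ and $1$ elsewhere.

**Step 3: Balls of the first kind.** Let $x=x^{\mathrm I}(p,d)$ with $|d|<s/4$. Let $w\notin B_r$ be an extreme point of $\operatorname{conv}(B^{\mathrm I}(v,d,f)\cup B_r)$. Since $r\le\lambda\cdot w\le\rho h+\eta+2\tau$, Lemma 1(ii) gives
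$$\lambda\cdot w\le h-\eta+2\tau.\tag{4.5}$$

*Delivery.* The point $w[\tau,\alpha_f,\beta_f]$ lies in $B(\rho v,(1-\tau/16)\eta)$. It therefore has depth $\tau\eta/32$ in both $B^{\mathrm{II}}(v,d';0)$ and $B^{\mathrm{II}}(v,d'+\varepsilon^2\mathbf 1_{-\theta};0)$, with $d'$ as in (4.4). The first ball is placed at $x$. The second is placed at a state $x^*$ that satisfies (D3) and $x^*_\theta\le x_\theta$. The frequency is $\alpha_f$ itself, so (D2) holds.

*Cover.* Put $m_j=96\tau d_j/s^2$ and $\bar m=\sum_jm_j$. For $a\in\operatorname{supp}\hat\alpha$, let
$$\ell_j(a)=\log\max\{p^a_j/p_j,\ \varepsilon\},$$
where the ratio is read as zero if $p_j=0$. By (4.3), $|\ell_j(a)|\le\log(2K/\varepsilon)$ and $\sum_a\hat\alpha(a)e^{\ell_j(a)}\le1+o(1)$.

Suppose first that some $a\in\operatorname{supp}\hat\alpha$ satisfies
$$h-g(a)-\sum_jm_j\ell_j(a)>\eta/4.\tag{4.6}$$
Let $d^a=(d+\rho\varepsilon\ell(a))^+$. Then $|d^a|\le s/2$ and $\tilde x=x^{\mathrm I}(p^a,d^a)\ge x$. By (4.2), $B^{\mathrm I}(v^a,d^a,f)\subset R(\tilde x)$. The height of this ball exceeds $\lambda\cdot w$ by
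$$\rho\varepsilon\Big[(1-\tau)(h-g(a))-\sum_jm_j\ell_j(a)\Big]+o(\varepsilon)\ \ge\ \rho\varepsilon(\eta/4-2\tau)+o(\varepsilon).$$
By Lemma 1(i), $w$ has depth of order $\varepsilon$ in it. So $w$ is covered by (4.1).

Suppose instead that (4.6) fails throughout $\operatorname{supp}\hat\alpha$. For every $\mu$ on this support, the Gibbs inequality gives
$$g(\mu)+\bar mD(\mu\|\hat\alpha)\ge h-\eta/4-o(1).\tag{4.7}$$
Use the pair $(\hat\alpha,\beta)$ and $t=\varepsilon^2$. Write $D=D(\mu\|\hat\alpha)\le\log(K/\varepsilon)$, and let $\tilde d=(d-tD\mathbf 1)^+$. Then $x^{\mathrm I}(p,\tilde d)\ge x-tD\mathbf 1$. Replacing $d$ by $\tilde d$ raises the radius by $t\bar mD+o(t)$. By Lemma 1(i), (4.5) and (4.7), the point $w[t,\mu,\beta]$ has depth at least
$$t\,\big[g(\mu)+\bar mD-\lambda\cdot w\big]+o(t)\ \ge\ t\eta/2$$
in $B^{\mathrm I}(v,\tilde d,f)$. This is (C1).

For (C2) there are two possibilities.

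- Every $a\notin\operatorname{supp}\hat\alpha$ has $g(a)\ge h-\eta/4$. Write an arbitrary $\mu$ as $\phi\mu_1+(1-\phi)\mu_2$, with $\mu_1$ on $\operatorname{supp}\hat\alpha$ and $\mu_2$ off it. The preceding computation, with $\phi D(\mu_1\|\hat\alpha)$ in place of $D$, gives the first alternative.
- Some $a$ has $g(a)<h-\eta/4$. Then $w$ has depth of order $\varepsilon$ in $B^{\mathrm I}(v^a,d,f)$. By (4.2), this ball is a translate, by a nonnegative vector, of a ball placed at $x^{\mathrm I}(p^a,d)$. Since $t=\varepsilon^2$, the second alternative holds.

**Step 4: Balls of the second kind.** Let $x=x^{\mathrm{II}}(p,d)$, $\omega=\omega(d)$ and $q=q(p,d)$. Let $w\notin B_r$ be an extreme point of the convex hull of $B_r$ and the balls for all debts. Then $w$ is the top of a highest ball, with some debt $(T,\alpha',\beta',\mu')$.

Put $H=\omega h+\eta$. The point $w$ is within $O(\bar T)$ of $\omega v+\eta\lambda$, and $\lambda\cdot w\ge r$. Lemma 1(ii) therefore gives
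$$h\ge r,\qquad\omega\ge r/2,\qquad H\le h-\eta.\tag{4.8}$$

*Case 1: $H\le\bar k(\lambda)-\eta/8$.* Choose $(\alpha_f,\beta_f)\in\mathcal P$ whose payoff $f$ satisfies $\lambda\cdot f=\bar k(\lambda)$. Use this pair with $t=\bar T$.

If $\lambda\cdot u(\mu,\beta_f)\ge\bar k(\lambda)-\eta/16$, then by Lemma 1(i) the point $w[t,\mu,\beta_f]$ has depth $t\eta/32$ in the original ball. Take $\tilde x=x$.

For every other $\mu$, Pinsker's inequality gives $D(\mu\|\alpha_f)\ge\eta^2/512\ge\iota$. Hence $tD(\mu\|\alpha_f)\ge2\sigma$. Take $\tilde x=x^{\mathrm I}(p,0)$, which is at least $x-2\sigma\mathbf 1$. The set $R(\tilde x)$ contains $B^{\mathrm I}(v,0,f)$, and it contains $B^{\mathrm I}(0,0,f)\subset B_r$. By convexity it contains $B^{\mathrm I}((\omega/\rho)v,0,f)$, whose height is
$$\tau\bar k(\lambda)+(1-\tau)(H-\tau\eta/16)\ \ge\ H+\tau\eta/16.$$
Apply Lemma 1(i), starting from the top of $B(\omega v,\eta)$. The point $w[t,\mu,\beta_f]$ has depth at least $\tau\eta/16-O(\bar T)-O(\tau^2/\eta)\ge\tau\eta/32$ in this ball. Thus (C1) and the first alternative in (C2) hold.

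For delivery, use the same pair and the same $t$, with $\mu=\alpha_f$ and $x^*=x^{\mathrm{II}}(p,d+\varepsilon^2\mathbf 1_{-\theta})$. This changes $\omega$ and $q$ by $o(1)$. A ball within $o(1)$ of the original one is therefore placed at $x^*$, and (D1)–(D3) hold.

*Case 2: $H>\bar k(\lambda)-\eta/8$.* I first compute the value of relaxing the constraint on debts. Let
$$\xi=\sup\frac{\big(\lambda\cdot u(\mu,\beta'')-H-\eta/8\big)^+}{D(\mu\|\alpha'')+\iota},\tag{4.9}$$
where the supremum is over $(\alpha'',\beta'')\in\mathcal P$ and $\mu$. By Pinsker's inequality, the numerator is at most $\sqrt{2D(\mu\|\alpha'')}$. Hence $\xi\le1/\sqrt{2\iota}$.

Write $g'=\lambda\cdot u(\mu',\beta')$ and $\bar D=D(\mu'\|\alpha')+\iota$. As a function of the time of the debt, the height of the ball is
$$\psi(T)=(1-e^{-T})g'+e^{-T}(H-\eta T/8)=H+T(g'-H-\eta/8)+O(T^2).$$
The same expansion holds for every debt. Since this debt gives a highest ball,
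$$T(g'-H-\eta/8)\ge q\xi-O(\bar T^2).$$
Let $\nu=\psi'(T)/\bar D$, which equals $(g'-H-\eta/8)/\bar D+O(\sigma/\iota^2)$. Using $T\bar D\le q$, $q\ge\sigma/2$ and (4.9), we obtain
$$|\nu^+-\xi|=O(\sigma/\iota^2).\tag{4.10}$$

Now fix $\theta$ with $x_\theta<\infty$. Let $A^+=\{a:\alpha_\theta(a)\ge\varepsilon\}$, and let $\mu^\circ$ be $\alpha_\theta$ conditioned on $A^+$. Let $\alpha^\circ=(1-\iota)\alpha+\iota\bar\alpha$, so that $(\alpha^\circ,\beta)\in\mathcal P$. By (4.3), $D^\circ=D(\mu^\circ\|\alpha^\circ)\le\log(K/\iota)$. For $a\in A^+$ and $j\ne\theta$, define
$$\ell_j(a)=\max\Big\{\log\frac{\alpha_j(a)}{\alpha_\theta(a)},\,-1\Big\},\qquad \ell_0(a)=\log\frac{(1-\iota)\alpha_\theta(a)}{\alpha^\circ(a)}\le\log\frac{\alpha_\theta(a)}{\alpha(a)}.$$
These numbers are $O(\log(1/\varepsilon))$ in absolute value. Since $\ell_j\le\alpha_j/\alpha_\theta-1$,
$$\mathbb E_{\mu^\circ}\ell_j\le o(1),\qquad\mathbb E_{\mu^\circ}\ell_0\ge D^\circ-2\iota.\tag{4.11}$$

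For $a\in A^+$, set $d^a_\theta=d_\theta$ and $d^a_j=(d_j+\rho\varepsilon\ell_j(a)+\varepsilon^2)^+$ for $j\neq\theta$. By (4.8), $\omega(d^a)\ge0$. Let $x^*=x^{\mathrm{II}}(p^a,d^a)$ and $q^a=q(p^a,d^a)$.

Bayes' rule shows that $x^*$ satisfies (D3). Because $\min_j x_j=0$ and $x^*\ge0$, the inequalities (D3) and $\min_jx^*_j=0$ give $c:=x_\theta-x^*_\theta\ge0$. Moreover,
$$q^a+c=q+\rho\varepsilon\log\frac{\alpha_\theta(a)}{\alpha(a)}\ \ge\ q+\rho\varepsilon\ell_0(a).$$

Adjust the time of the debt to $T^a=(T+\rho\varepsilon\ell_0(a)/\bar D)^+$, except that $T^a=T$ if $\nu\le0<\ell_0(a)$. In all cases,
$$T^a\bar D\le q^a+c,\qquad \psi(T^a)-\psi(T)\ge\nu^+\rho\varepsilon\ell_0(a)+o(\varepsilon).\tag{4.12}$$
Consider the ball given by the formula for $B^{\mathrm{II}}(v^a,d^a;T^a)$. Its debt may exceed the limit $q^a$, which I correct below. Its height exceeds $\lambda\cdot w$ by at least
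$$\varepsilon\Big[e^{-T}\omega\,(h-g(a))-\frac{2\rho e^{-T}h}{\sigma^2}\sum_{j\ne\theta}d_j\ell_j(a)+\rho\nu^+\ell_0(a)\Big]+o(\varepsilon).$$
Average the bracket under $\mu^\circ$. Using (4.11), $h>0$ and $e^{-T}\omega\le\rho$, the average is at least
$$e^{-T}\omega\,\big(h-g(\mu^\circ)+\nu^+D^\circ\big)-2\iota\nu^+-o(1).$$
By (4.9), $g(\mu^\circ)\le H+\eta/8+\xi(D^\circ+\iota)$. Together with (4.8) and (4.10), this gives
$$h-g(\mu^\circ)+\nu^+D^\circ\ \ge\ \tfrac78\eta-\sqrt\iota-O\big(\sigma\iota^{-2}\log(K/\iota)\big)\ \ge\ \tfrac34\eta .$$
The average is therefore at least $\frac r4\cdot\frac34\eta-3\sqrt\iota\ge r\eta/8$.

Fix an action $a\in A^+$ that does at least as well as the average. The center has moved by at most a constant times $\varepsilon\log(1/\varepsilon)$. By Lemma 1(i), $w$ has depth of order $\varepsilon$ in $B^{\mathrm{II}}(v^a,d^a;T^a)$.

Finally, play out the excess debt. Let $T'=(T^a-q^a/\bar D)^+$ and $t=1-e^{-T'}$. By (4.12), $T'\bar D\le c$, which gives (D2) for $(\alpha',\beta')$ and $\mu'$. Also $T'\le T$, because $q^a\ge\sigma/2$ while $T^a-T=o(1)$.

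The map $z\mapsto z[t,\mu',\beta']$ is a dilation by the factor $e^{T'}$. It sends a ball of the second kind with time $T''\ge T'$ to a ball concentric with the one for time $T''-T'$. The image has a radius smaller than the latter ball's by $e^{-(T''-T')}\eta T'/8$. This has two consequences.

- The point $w[t,\mu',\beta']$ has depth of order $\varepsilon$ in $B^{\mathrm{II}}(v^a,d^a;T^a-T')$. This debt respects the limit $q^a$, so by (4.2) the ball lies in $R(x^*)$.
- The same point has depth $\eta t/16$ in $B^{\mathrm{II}}(v,d;T-T')\subset R(x)$.

These give (D1), so $w$ is delivered to $\theta$.

To see that $w$ is covered, apply this construction to a type with $x_\theta=0$. Then $c=0$, so $T'=0$ and $x^*\ge x$. Now use (4.1). This completes the proof of Proposition 1. ∎

### 4.3 Tightness: Equilibrium Construction

Say that a belief $p$ is *$\zeta'$-close* to $x$ if its support is $\{j:x_j<\infty\}$ and $|\varepsilon\log p_j+x_j|\le\zeta'$ on this support.

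**Proposition 2.** *Let $R$ be self-generating. There are $\zeta'>0$ and $\underline\delta<1$ such that the following holds for all $\delta>\underline\delta$. If $w\in R(x)$ and $p$ is $\zeta'$-close to $x$, then some equilibrium starting from $p$ gives each type $\theta$ at most $w_\theta$, and exactly $w_\theta$ if $p_\theta>0$.*

*Proof.* In this proof, constants depend only on $R$ and the stage game. Let $p^x$ be the belief proportional to $(e^{-x_j/\varepsilon})_j$. Then $e^{-x_j/\varepsilon}/n\le p^x_j\le e^{-x_j/\varepsilon}$, so $p^x$ is $\zeta'$-close to $x$ for small $\varepsilon$.

Play proceeds in blocks. When $a$ is played against the prescribed $\beta$, the promise $w$ is updated to $w[\varepsilon,a,\beta]$.

A *plan* specifies a distribution over player 1's action sequences, stopped within a bounded time, together with a terminal belief for each stopped sequence. At every stage the short-run player best replies to the conditional distribution of the next action. The belief at any point of a plan is the conditional expectation of its terminal belief. Every terminal belief will be some $p^{\tilde x}$, paired with a promise in $R(\tilde x)$.

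Fix a generated point $w$ of $R(x)$.

**Step 1: The cover plan.** Let $U=R(x)\cup B(w,\zeta/4)$. I claim that from any promise in $U$ there is a plan whose initial belief $\hat p$ satisfies
$$\hat p_j\le Q_\varepsilon e^{-x_j/\varepsilon}\quad\text{for all }j,\tag{4.13}$$
where $Q_\varepsilon$ is polynomial in $1/\varepsilon$.

From a promise in $R(x)$, stop at once with belief $p^x$. Otherwise take $(t,\alpha,\beta)$ from (C1). Draw actions independently from $\alpha$ for $N$ periods, where $N$ is the least integer with $t_N=1-\delta^N\ge t$. Let $\hat\mu$ be the discounted frequency of the actions. The final promise is within $\zeta/2+o(1)$ of $w[t,\hat\mu,\beta]$. It thus lies in $R(\tilde x)$, where $\tilde x$ is the state that (C1) assigns to $\hat\mu$. Stop with belief $p^{\tilde x}$.

Actions outside $\operatorname{supp}\alpha$ are handled by (C2). Under its first alternative, complete the $N$ periods and use the state that it provides. Under the second, stop at the first such action. The promise is then in $R(\tilde x)+\mathbb R^n_+$ for some $\tilde x$. Lower it to a point of $R(\tilde x)$, and set the belief to $p^{\tilde x}$.

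By (C1), $\hat p_j\le e^{-x_j/\varepsilon}\,\mathbb E\exp(t_ND(\hat\mu\|\alpha)/\varepsilon)$. Let $\mu_i$ be the undiscounted frequency of the first $i$ actions. Summation by parts gives
$$\frac{t_N}{\varepsilon}\,\hat\mu=\sum_{i=1}^N\nu_i\,i\,\mu_i,\qquad \nu_i=\delta^{i-1}-\delta^i\ \ (i<N),\quad \nu_N=\delta^{N-1}.$$
The weights $\nu_i$ sum to one. By convexity of $D$ and of the exponential,
$$\mathbb E\,e^{t_ND(\hat\mu\|\alpha)/\varepsilon}\le\max_{i\le N}\mathbb E\,e^{iD(\mu_i\|\alpha)}\le(N+1)^{|A|}.$$
The last inequality holds because $\mu_i$ takes at most $(i+1)^{|A|}$ values, and each value $\mu$ has probability at most $e^{-iD(\mu\|\alpha)}$. This proves (4.13).

**Step 2: A plan for type $\theta$.** Take $(t,\alpha,\beta,\mu,x^*)$ from delivery to $\theta$, and let $c=x_\theta-x^*_\theta\ge0$. The *reference path* is the segment $w[t',\mu,\beta]$, $0\le t'\le t$.

By (D1) and convexity, its point at $t'$ has depth $\zeta t'/2$ in $R(x)$. Its points with small $t'$ are within $\zeta/8$ of $w$. There is thus a constant $\zeta_1\in(0,\zeta)$ such that the $\zeta_1$-neighborhood of the reference path lies in $U$.

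Start from any promise within $o(1)$ of $w$. Draw actions independently from $\alpha$ for $N'=\lfloor\log(1-t)/\log\delta\rfloor$ periods. If after $i$ periods the promise is more than $\zeta_1/2$ from $w[1-\delta^i,\mu,\beta]$, *abort* and switch to the cover plan. This is possible because the promise is still in $U$. If there is no abort, the final promise lies in $R(x^*)$. Stop with belief $p^{x^*}$.

Let $P$ be the probability of no abort. I claim that, for a constant $\zeta_2>0$ and all small $\varepsilon$,
$$(1-P)/P\le e^{(c-\zeta_2)/\varepsilon}.\tag{4.14}$$

Suppose that the actions are drawn independently from some $\mu''$. The gap between the promise and the reference point is then, up to a factor of at most 2 and an error $o(1)$, the sum of two terms. One is a drift of size at most $t\|\mu''-\mu\|_1$. The other is a martingale with $O(1/\varepsilon)$ increments, each of size $O(\varepsilon)$. By Azuma's maximal inequality, there are constants $\gamma\in(0,1)$ and $\zeta_3>0$ such that the abort probability is at most $e^{-\zeta_3/\varepsilon}$ whenever $t\|\mu''-\mu\|_1\le\gamma$.

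If $c\le\gamma^2$, then (D2) and Pinsker's inequality give $t\|\alpha-\mu\|_1\le\sqrt{2tc}\le\gamma$. Taking $\mu''=\alpha$ yields (4.14).

If $c>\gamma^2$, take $\mu''=(1-\gamma)\mu+\gamma\alpha$, so that $t\|\mu''-\mu\|_1\le\gamma$. By (D2) and convexity, $N'D(\mu''\|\alpha)\le(1-\gamma)c/\varepsilon$. The data-processing inequality, applied to the event of no abort, gives
$$(1-e^{-\zeta_3/\varepsilon})\log(1/P)\le(1-\gamma)c/\varepsilon+\log2 .$$
Since $\gamma c>\gamma^3$, this again yields (4.14).

Let $p^{(\theta)}$ be the initial belief of this plan. By (D3), (4.13) and (4.14), for $j\ne\theta$,
$$\frac{p^{(\theta)}_j}{p^{(\theta)}_\theta}\le e^{(x_\theta-x_j)/\varepsilon}\Big(e^{-\zeta/\varepsilon}+nQ_\varepsilon e^{-\zeta_2/\varepsilon}\Big).\tag{4.15}$$
In particular, $p^{(\theta)}_j=0$ whenever $x_j=\infty$.

**Step 3: Matching the belief exactly.** Let $\zeta'=\min\{\zeta,\zeta_2\}/4$, and let $p$ be $\zeta'$-close to $x$. On the support of $p$, define the matrix
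$$M_{j\theta}=\frac{p^{(\theta)}_j/p_j}{p^{(\theta)}_\theta/p_\theta}.$$
Its diagonal entries equal one. By (4.15), its other entries are at most $1/(3n)$ for small $\varepsilon$. The equation $Mz=\mathbf 1$ therefore has a solution with $\|z-\mathbf 1\|_\infty\le1/2$. It follows that $p=\sum_\theta\phi_\theta p^{(\theta)}$ for positive weights $\phi_\theta=z_\theta p_\theta/p^{(\theta)}_\theta$, which necessarily sum to one.

Use the first $n$ periods of the block to select a plan. Partition $A^n$ into nonempty cells, one for each $\theta$ in the support. Choose a full-support distribution on $A^n$ that gives cell $\theta$ probability $\phi_\theta$. The short-run players best reply to the induced conditional distributions, and the promise moves by $o(1)$. Play then follows plan $\theta$, provided that every sequence in the cell leads to the same belief $p^{(\theta)}$. This last requirement can be met exactly, as follows.

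The initial belief of the plan in Step 2 depends on the promise from which it starts, and that promise differs across sequences in a cell. Fix the conditional distribution within each cell to be uniform. Then let $p^{(\theta)}$ denote the average of the initial beliefs over the cell. Inequality (4.15) is preserved by averaging, so the weights $\phi_\theta$ exist as above. Each sequence is followed by its own version of plan $\theta$. The resulting block is a plan with initial belief exactly $p$.

**Step 4: Incentives.** At the start of a block, remove the component of the promise that lies in $C(x)$. Use the public signal to select a generated point, and play the block from Step 3. Repeat this forever. Promises remain bounded, and each block lasts at least one period.

Within a block, let $p(\mathsf h)$ be the belief at history $\mathsf h$, and let $\alpha(\mathsf h)$ be the distribution of the next action. A type with $p_\theta(\mathsf h)>0$ plays $a$ with probability $\alpha(\mathsf h)(a)\,p_\theta(\mathsf h,a)/p_\theta(\mathsf h)$. These probabilities sum to one, they aggregate to $\alpha(\mathsf h)$, and they satisfy Bayes' rule. The short-run players therefore best reply. A type with zero current probability plays any best reply.

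For every type and every action, the current promise is at least $\varepsilon$ times the stage payoff plus $\delta$ times the expected next promise. The promise thus bounds the payoff from every strategy. A type with positive probability who follows his strategy keeps positive probability, so his promise is never lowered. He obtains it exactly, and his strategy is optimal. ∎

**Proof of Theorem 1.** The set $W$ is nonempty by Lemma 2. It is convex because convex hulls of self-generating families are self-generating. It is bounded by Proposition 2.

For any $\gamma>0$, finitely many points, each in some $R(0)$, form a $\gamma$-net of $W$. The priors in the theorem are eventually $\zeta'$-close to $0$. By Proposition 2, all points of the net belong to $E_\delta(\pi_\delta)$ for large $\delta$. Proposition 1 gives the reverse approximation. ∎

### 4.4 Proof of Theorem 2

I prove a quantitative version that is also needed in Section 5. The normalization of Section 4.1 remains in force, and $\|x\|=\max_jx_j$.

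**Proposition 3.** *Let $v\in F\cap Z^*$ and $\rho\in[\frac12,1)$. Let $D_0\in(0,\infty)$ be such that $D(\mu\|\alpha)\ge D_0$ whenever $(\alpha,\beta)\in\mathcal P$ and $|u(\mu,\beta)-u(\alpha,\beta)|\ge\eta/2$. Put $\bar x=\eta^2D_0/100$. Then some self-generating family satisfies*
$$\rho\,(1-\|x\|/\bar x)\,v\in R(x)\qquad\text{whenever }\|x\|\le\bar x .$$

*Proof.* Take a self-generating family $\hat R\supset R^0$ and a state $\hat x$ such that $\hat R(\hat x)$ has a point within $\eta/8$ of $v$. By convexity, $\hat R(\hat x)\supset B(\omega v,15\eta/8)$ for all $\omega\in[0,\rho]$.

At each state with $\|x\|\le\bar x$, add the ball $B(\omega v,\eta)$ with $\omega=\rho(1-\|x\|/\bar x)$, and take the convex hull. Let $w=\omega v+\eta\lambda$ be a new extreme point, so that $\lambda\cdot w\ge r$. By Lemma 1(ii) and $v\in F$, we have $\omega\ge r/2$ and $\lambda\cdot w\le\bar k(\lambda)-\eta$.

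Choose $(\alpha,\beta)$ attaining $\bar k(\lambda)$, and let $t=\eta^2/100$. For every $\mu$, $|w[t,\mu,\beta]-w|\le2.1t$. There are two possibilities.

- If $|u(\mu,\beta)-u(\alpha,\beta)|<\eta/2$, then $w[t,\mu,\beta]$ has depth $t\eta/4$ in $B(\omega v,\eta)$, by Lemma 1(i).
- Otherwise $tD(\mu\|\alpha)\ge\|x\|$, so the state $\hat x$ is allowed in (C1). The point has depth $\eta/2$ in $\hat R(\hat x)$.

Hence $w$ is covered. For delivery, take $\mu=\alpha$, and let $x^*$ be $x+\zeta\mathbf 1_{-\theta}$ minus its smallest coordinate. This changes $\omega$ by at most $\zeta/\bar x$, so (D1)–(D3) hold for small $\zeta$. ∎

Pinsker's inequality allows $D_0=\eta^2/8$. Setting $x=0$ and letting $\rho\to1$ gives $F\cap Z^*\subset W$. If $v\in W_\theta$, then Lemma 2(i) applies to $B(\rho v,(1-\rho)r)$. Hence $W_\theta\subset Z^*$, and Theorem 2 follows from the convexity of $W$. ∎

## 5. The Effect of Rare Actions

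This section applies the characterization in both directions to show that it cannot be replaced by a linear program.

There are two types, and $A=\{0,1,2\}$. Given $0<\gamma_2\le\gamma_0<1/4$, let
$$\alpha^*=(\gamma_0,\ 1-\gamma_0-\gamma_2,\ \gamma_2),\qquad f=1-\gamma_0+\gamma_2 .$$
Thus $f$ is the mean of $a$ under $\alpha^*$. The short-run player has two kinds of actions.

- A *trade* $z\in\{0,1\}^2$ pays her $0$ and gives player 1 the payoff vector $az$.
- A *bet* $(i,z)\in A\times\{0,1\}^2$ pays her $\mathbf 1\{a=i\}-\alpha^*(i)$ and gives player 1 the payoff vector $-z$.

Trades are best replies if and only if $\alpha=\alpha^*$. Against every $\alpha$, some bet is a best reply, and its component $z$ is arbitrary. Consequently,
$$F=\operatorname{conv}\big([-1,0]^2\cup[0,f]^2\big),\qquad W_1\supset[-1,0]\times[-1,\infty),$$
and symmetrically for $W_2$. Assumption 1 holds, with center $(-\frac12,-\frac12)$.

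Under complete information each type's highest payoff is $0$, because a player who mixes according to $\alpha^*$ must be willing to play action $0$. Let
$$M(\gamma_0,\gamma_2)=\max_{v\in W}\,(v_1+v_2).$$

**Theorem 3.** *There is a constant $c_0>0$ such that, for every integer $N\ge4$, all limit points of $M(\gamma,\gamma^N)$ as $\gamma\to0$ lie in*
$$\Big[1+\frac{c_0}{10N},\ \ 1+\frac2{\sqrt N}\Big].$$
*Consequently, $M$ is not a semialgebraic function of $(\gamma_0,\gamma_2)$.*

The function $k$ does not depend on $(\gamma_0,\gamma_2)$, and the limit of $F$ as $\gamma\to0$ does not depend on $N$. Yet the limiting behavior of $W$ depends on $N$.

The stage payoffs are affine in $(\gamma_0,\gamma_2)$. By the Tarski–Seidenberg theorem, no finite system of polynomial inequalities in the stage payoffs can describe $W$, even with auxiliary variables and quantifiers. This rules out programs of the kinds used by Fudenberg and Levine (1994), Shalev (1994) and Pei (2020, 2021).

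*Proof.* Let $L=\log(1/\gamma)$.

**Upper bound.** Fix a self-generating family. Put
$$\xi=\frac1{NL},\qquad\kappa=1+\xi\log2,\qquad\chi=N^{-1/2}\le\tfrac12 .$$
Since $\sum_a\alpha^*(a)e^{a/\xi}\le2e^{1/\xi}$, the Gibbs inequality gives
$$u_\theta(\mu,\beta)\le\kappa+\xi D(\mu\|\alpha)\qquad\text{for all }(\alpha,\beta)\in\mathcal P\text{ and all }\mu .$$
For each pair in $\mathcal P$ there is also a frequency $\mu^0$ with $u(\mu^0,\beta)\le0$ and $D(\mu^0\|\alpha)\le L$. It is the point mass on action $0$ if $\alpha=\alpha^*$, and it is $\alpha$ otherwise. Each supremum below is finite and is approached by generated points.

*(a) If $w\in R(x)$ and $x_\theta<\infty$, then $w_\theta\le\kappa+\xi x_\theta$.*

Let $S$ be the supremum of $w_\theta-\xi x_\theta$. At a generated point, (D1) and (D2) give
$$w_\theta\le t(\kappa+\xi D)+(1-t)(S-\zeta+\xi x^*_\theta)\le\xi x_\theta+t\kappa+(1-t)(S-\zeta).$$
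If $S>\kappa$, this yields $S\le S-\zeta/2$, a contradiction.

*(b) If $w\in R(0,x_2)$, then $w_1\le\varphi(x_2):=\max\{\chi,\ \kappa-\chi x_2/L\}$.*

For $x_2=0$ this follows from (a). Let $S$ be the supremum of $w_1-\varphi(x_2)$, and suppose that $S>0$. Apply (C1) at a generated point with $x_2>0$.

If $tL<x_2$, use $\mu^0$. Then $\tilde x_2\ge x_2-tL>0$, so $\tilde x_1=0$. Since $\varphi\ge\chi$,
$$w_1\le(1-t)\big(S-\zeta+\varphi(x_2)+t\chi\big)\le\varphi(x_2)+S-\zeta/2 .$$

If $tL\ge x_2$, use $\mu=(1-\phi)\alpha+\phi\mu^0$ with $\phi=x_2/(2tL)$. Then $tD(\mu\|\alpha)\le x_2/2$, so again $\tilde x_1=0$. By (a),
$$w_1\le t(1-\phi)\kappa+(1-t)\kappa=\kappa-\kappa x_2/(2L)\le\varphi(x_2).$$
Thus $S\le\max\{0,S-\zeta/2\}$, a contradiction.

*(c) The sum of payoffs.* Let $x_0=\kappa L/\chi$. By (b) and symmetry, $\min\{w_1,w_2\}\le\chi$ whenever $\|x\|\ge x_0$. Let $S$ be the supremum of $w_1+w_2$ over states with $\|x\|<x_0$. At these states, (a) bounds each coordinate by $\kappa+\xi x_0$.

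Suppose that $S>\kappa+\xi x_0+\chi$. Take a generated point at such a state whose sum exceeds both this number and $S-\zeta$. Both of its coordinates exceed $\chi$. In (C1), the continuation $w[t,\mu^0,\beta]$ is at least $w$. Its state must therefore satisfy $\|\tilde x\|<x_0$. It has depth $\zeta$, so its sum is at most $S-\zeta$, a contradiction. Hence
$$M\le\kappa+\xi x_0+\chi=\kappa(1+N^{-1/2})+N^{-1/2},$$
and $\kappa\to1$ as $\gamma\to0$.

**Lower bound.** I construct two payoff vectors at the same state $x=(0,x_2)$ and take a mixture of them.

For the first vector, apply Proposition 3 to $(f,0)\in F\cap W_2$ with $\rho=9/10$. The normalizing constants do not depend on $\gamma$ or $N$. For small $\gamma$, a frequency that changes payoffs by a fixed amount requires $\alpha=\alpha^*$, and it must put a fixed weight on $\{0,2\}$. Moreover,
$$D(\mu\|\alpha^*)\ge(1-\mu(1))L-\log3 .$$
So $D_0$ can be taken proportional to $L$. There is then an absolute constant $c_0\in(0,\frac12]$ such that $x_2=c_0L\le\bar x/10$.

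In the original coordinates, the proposition yields a family whose set at $x$ contains
$$w^1=(-\tfrac12,-\tfrac12)+\omega\,(f+\tfrac12,\ \tfrac12),\qquad\text{with }0.81\le\omega\le1 .$$
Since $f\ge3/4$, we have $w^1_1\in[\frac12,f]$ and $w^1_2\in[-\frac12,0]$.

For the second vector, note that $(0,f)\in W$ by Theorem 2. After enlarging the family, we may take $w^*$ in the interior of $R(0)$, arbitrarily close to $(0,f)$, with $w^*_1\in(-1,0)$. Put
$$t=1-e^{-c_0/N},\qquad w^2=t\,(0,2)+(1-t)w^* .$$
Both $w^*$ and $w^2$ are interior to $W_1$. By Lemma 2(i), we may assume that they are interior to $R(e^1)$.

Add $w^2$ and a small ball around $w^*$ to $R(x)$, and take the convex hull. The family remains self-generating, for three reasons.

- All the added points are covered, and delivered to type 1, by moving to $e^1$.
- The points of the ball are delivered to type 2 with a stretch of length zero and $x^*=0$.
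- The point $w^2$ is delivered to type 2 with $x^*=0$, the length $t$, the pair consisting of $\alpha^*$ and the trade $(0,1)$, and $\mu$ the point mass on action $2$. Indeed, $-\log(1-t)\,D(\mu\|\alpha^*)=(c_0/N)\cdot NL=x_2$.

Letting $w^*\to(0,f)$ shows that $Z^*$ contains the segment from $w^1$ to $(0,\,f+t(2-f))$. The point of this segment with second coordinate $f$ puts weight at least $2t/5$ on $w^1$. Its first coordinate thus lies in $[t/5,f]$. It belongs to $F\cap Z^*$, and hence to $W$. Since $t\ge c_0/(2N)$ and $f\to1$, the lower bound follows.

**No algebraic relation.** A semialgebraic function satisfies a nonzero polynomial equation. Suppose that
$$\sum_{i,j}P_{ij}(M)\,\gamma_0^i\gamma_2^j=0 .$$
Among the nonzero polynomials $P_{ij}$, choose one with the least $j$ and, subject to that, the least $i$. For large $N$, substitute $(\gamma_0,\gamma_2)=(\gamma,\gamma^N)$, divide by $\gamma^{i+Nj}$, and let $\gamma\to0$. Every limit point of $M(\gamma,\gamma^N)$ is then a root of $P_{ij}$.

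These limit points exceed $1$ and converge to $1$ as $N\to\infty$. So $P_{ij}$ has infinitely many roots, a contradiction. ∎

## 6. Conclusion

Under an interiority condition, a patient player with rational types has a well-defined limit payoff set against short-run opponents in any finite stage game. The set depends on which types are possible, but not on their prior probabilities. It includes every commitment payoff vector that one type could sustain alone. Beyond those, it is shaped by how costly it is, in relative entropy, for unlikely types to surprise the opponents and to cover for one another.

The characterization is a fixed point, and I have not given an algorithm with an error bound for computing it. Imperfect monitoring, interdependent values, and games that fail Assumption 1 remain open.
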